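# Asymptotic stability of the degree-one abelian Higgs vortex in the energy space, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $(1+2)$-dimensional abelian Yang–Mills–Higgs equations at self-dual coupling. We prove that every smooth degree-one solution whose rest mass is close to the Bogomolny bound converges as $t\to\infty$, locally in the energy norm, to a Lorentz-boosted vortex. The velocity of the vortex has a limit. No symmetry or spatial decay is assumed, and only the excess energy has to be small.

Outside the equivariant class the vortex moves, and the linearized operator has two threshold resonances in addition to its internal mode. The proof combines an approximate convexity property of the energy distribution, which keeps radiation from returning to the vortex, with a virial estimate and a Fermi Golden Rule for one of the resonances.

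## 1. Introduction

### 1.1. The abelian Yang–Mills–Higgs model

Let $\phi:\mathbb R^{1+2}\to\mathbb C$ and let $A$ be a real $1$-form. Set $\mathbf D_\mu=\partial_\mu-iA_\mu$, $F=dA$, $B=F_{12}$, $E_j=F_{0j}$ and $s=\frac12(|\phi|^2-1)$. At self-dual coupling the field equations are

$$
\begin{gathered}
\mathbf D_0^2\phi=\mathbf D_j\mathbf D_j\phi-s\phi,\qquad \operatorname{div}E=\operatorname{Im}(\bar\phi\,\mathbf D_0\phi),\\
\partial_tE_1=-\partial_2B+\operatorname{Im}(\bar\phi\,\mathbf D_1\phi),\qquad \partial_tE_2=\partial_1B+\operatorname{Im}(\bar\phi\,\mathbf D_2\phi).
\end{gathered}\tag{1.1}
$$

They are gauge and Poincaré invariant. For global existence see [BM]. Writing $|\mathbf D\phi|^2=|\mathbf D_1\phi|^2+|\mathbf D_2\phi|^2$, the stress-energy tensor is

$$
\begin{aligned}
\Theta^{00}&=\tfrac12\big(|\mathbf D_0\phi|^2+|E|^2+|\mathbf D\phi|^2+B^2+s^2\big),\qquad
\Theta^{0j}=-\operatorname{Re}(\overline{\mathbf D_0\phi}\,\mathbf D_j\phi)-E_kF_{jk},\\
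\Theta^{jk}&=\operatorname{Re}(\overline{\mathbf D_j\phi}\,\mathbf D_k\phi)-E_jE_k+\tfrac12\delta_{jk}\big(|\mathbf D_0\phi|^2+|E|^2-|\mathbf D\phi|^2+B^2-s^2\big).
\end{aligned}
$$

It satisfies $\partial_\mu\Theta^{\mu\nu}=0$ and the dominant energy condition. The energy and momentum are $\mathsf E=\int\Theta^{00}$ and $\mathsf P^j=\int\Theta^{0j}$. The rest mass is $(\mathsf E^2-|\mathsf P|^2)^{1/2}$.

### 1.2. The self-dual structure

We identify planar vectors with complex numbers and put $\mathbf D_\pm=\mathbf D_1\pm i\mathbf D_2$, $\partial_\pm=\partial_1\pm i\partial_2$. Define

$$
\Pi=(\Pi_1,\Pi_2)=(\mathbf D_0\phi,\,E),\qquad W=(w,h)=(\mathbf D_+\phi,\ B+s).
$$

The degree is the integer $\frac1\pi\int\big(\operatorname{Im}(\overline{\mathbf D_1\phi}\,\mathbf D_2\phi)-sB\big)$. Bogomolny's identity [Bo] reads

$$
\mathsf E=\pi\deg+\tfrac12\|\Pi\|_{L^2}^2+\tfrac12\|W\|_{L^2}^2 .
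$$

Up to gauge and translation, the only degree-one minimizer is the vortex [JT]

$$
\Phi=U(r)e^{i\theta},\qquad A^0=a(r)\,d\theta,\qquad rU'=bU,\quad a'=rB_0,\qquad b:=1-a,\quad B_0:=\tfrac12(1-U^2).
$$

The profiles $U$ and $a$ increase from $0$ to $1$ and converge exponentially.

### 1.3. Main result

**Theorem 1.1.** *There is $\varepsilon_0>0$ with the following property. Let $(\phi,A)$ be a smooth finite-energy solution of (1.1) of degree one, with rest mass at most $\pi+\varepsilon^2$, where $0<\varepsilon\le\varepsilon_0$. Then there is a Lorentz frame, moving with velocity $O(\varepsilon)$ relative to the center-of-mass frame, in which the following holds. There are a Lipschitz curve $y(t)$ and a gauge such that*

$$
(\phi,A_1,A_2)(t,y(t)+x)=(\Phi,A^0_1,A^0_2)(x)+u(t,x),\qquad \sup_t\big(\|u(t)\|_{H^1}+\|\Pi(t)\|_{L^2}\big)\lesssim\varepsilon,
$$

*and, for every $K>0$,*

$$
\lim_{t\to+\infty}\Big(|\dot y(t)|+\|u(t)\|_{H^1(|x|<K)}+\|\Pi(t)\|_{L^2(|x-y(t)|<K)}\Big)=0 .
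$$

Thus a vortex moving at any subluminal speed is asymptotically stable under arbitrary small perturbations in the energy norm. Smoothness is only a qualitative hypothesis: no bound on a higher norm is used. The convergence is local because the excess energy is conserved. We claim no decay rate, and we do not prove that the radiation scatters.

The proof uses two computer-assisted facts from [L1], recalled in Proposition 4.1. The remaining spectral conditions are verified here by hand.

### 1.4. References

Linear and orbital stability of the vortex were proved in [GS, Gu]. Quantitative stability of the Bogomolny bound is due to [Ha, Zh], and slow vortex motion was analyzed in [St].

The closest earlier result is that of Lührmann, Palacios, Pusateri, Schlag and Shahshahani [L3], which builds on [L1]. They prove asymptotic stability, with decay rates, for equivariant perturbations that are small in a weighted Sobolev norm and in $H^N$ for large $N$. Theorem 1.1 removes the symmetry, the weights and the smallness of higher derivatives.

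Our notion of asymptotic stability is the one used for kinks on the line in [KMM, KMMV, KM]. Moving kinks with an internal mode were treated recently in [CLY], under a hypothesis that excludes threshold resonances.

We borrow several ideas:

- Radiation damping goes back to [Si, BP, SW], and its coupling with virial estimates to [KMM, KM].
- The factorization of the linearized operator is from [We, AGM, L1]. Evolution equations for $W$ are used in the parabolic setting in [Zh].
- The division into a monotonicity step and a rigidity step follows [MM].
- Section 5 uses the sup-convolution of [LL]. It is inspired by Graf's convex function and by asymptotic velocities in $N$-body scattering [Gr, De].

### 1.5. Organization of the paper

Section 2 outlines the argument. Section 3 derives the modulated equations, and Section 4 collects the linear theory. Section 5 treats the stress-energy tensor at large scales. The virial estimate is proved in Section 6 and the damping estimate in Section 7. Section 8 completes the proof.

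### 1.6. Notation and conventions

We write $\langle f,g\rangle=\int f\bar g$ and $B_K=\{|x|<K\}$. An unlabeled norm is an $L^2$ norm. For a Sobolev space $X$ and a fixed bump function $\chi$, set $|f|_X(x)=\|\chi(\cdot-x)f\|_X$ and $\|f\|_{\ell^qX}=\||f|_X\|_{L^q}$. We put $\mathcal H=H^1\times L^2$ and $\mathcal H^{-1}=L^2\times H^{-1}$. Implicit constants never depend on $\varepsilon$.

## 2. Overview of the proof of Theorem 1.1

There are two obstacles beyond those of the equivariant problem. First, finite-energy radiation has no decay rate and could refocus on the vortex at arbitrarily late times. Second, the linearized operator has an $s$-wave and a $p$-wave resonance at the threshold. The latter barely fails to be square integrable and behaves much like a second internal mode.

**No return.** Integrate $\Theta$ along parallel lines. The resulting conserved $2\times2$ tensor is, up to signs, the Hessian of a function $\Psi$ on $\mathbb R^{1+1}$. For linear waves $\Psi$ is nearly convex. A sup-convolution only sees strips of small energy, where the field is nearly linear. Hence $\Psi$ is nearly convex for the nonlinear solution too, with a power-saving error. This yields the limiting velocity. It also shows that, in the limiting rest frame and at late times, averages of momentum and stress at scale $L$ near the vortex are $O(L^{-1/30})$.

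**Rigidity.** We use a virial multiplier growing like $|x|^{1/400}$, so that its boundary terms vanish by the previous step. The multiplier is a dilation on a disc of radius at least $(R^2+|t|)^{1/2}$ containing the vortex. The identity bounds a kinetic energy $\mathcal S$ by a quartic quantity $\mathcal Q$. The Fermi Golden Rule, for the internal mode and for the $p$-wave resonance, gives $\mathcal Q\ll\mathcal S$.

The errors in these inequalities are critical for the scaling $t\sim|x|^2$, so we use them twice. The first use shows that every late-time limit of the quartic density has finite mass. The second shows that this mass is zero.

## 3. Setting up the analysis

### 3.1. First-order form of the equations

Define

$$
\mathcal B_{\phi,A}(\psi,\alpha)=(\mathbf D_+\psi-i\phi\alpha,\ -i\partial_-\alpha+\bar\phi\psi),\qquad
\mathcal B_{\phi,A}^*(w,h)=(-\mathbf D_-w+\phi h,\ -i\partial_+h+i\bar\phi w).
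$$

We have $\mathbf D_-\mathbf D_+=\mathbf D_j\mathbf D_j+B$ and $[\mathbf D_0,\mathbf D_+]=-iE$. With these identities, (1.1) gives

$$
\mathbf D_0W=\mathcal B_{\phi,A}\Pi,\qquad \mathbf D_0\Pi=-\mathcal B^*_{\phi,A}W,\tag{3.1}
$$

where $\mathbf D_0$ acts as $\partial_t$ on second components. Consequently

$$
\partial_t^2h-\Delta h+|\phi|^2h=|\Pi_1|^2-|w|^2.\tag{3.2}
$$

The density $|\Pi|^2+|W|^2$ obeys a local conservation law whose flux is bounded by the density.

The energy-momentum vector is Lorentz covariant and the degree is Lorentz invariant. To see this, integrate the corresponding conserved currents between two spacelike planes. The lateral fluxes vanish by finite speed of propagation. We may therefore start in the center-of-mass frame. After a further boost of size $O(\varepsilon)$ we still have $\|\Pi\|+\|W\|\lesssim\varepsilon$, and this is all we use.

### 3.2. The linearized operator

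Let $D$ be the covariant derivative of $A^0$, acting as $\nabla$ on second components. Put $\mathcal B=\mathcal B_{\Phi,A^0}$ and $\mathcal L=\mathcal B^*\mathcal B$. Then

$$
M:=\mathcal B\mathcal B^*=\operatorname{diag}(M_1,M_2),\qquad M_1=1-D_-D_+,\qquad M_2=-\Delta+U^2 .
$$

The operator $M$ is strictly positive. The kernel of $\mathcal B$ is $\mathbb C\mathcal T$, where $\mathcal T=(\frac12D_-\Phi,\,iB_0)$ generates translations [We, St] and $\|\mathcal T\|^2=\pi$. Let $P^\perp$ be the projection onto $\mathcal T^\perp$.

We call an operator *local* if it is a finite sum of compositions of the following:

- $D$ and $M^{-1}$;
- multiplications by functions with exponentially decaying covariant derivatives;
- constant real-linear maps of second components;
- finite-rank operators with exponentially decaying kernels.

The kernel of $M^{-1}$ decays exponentially. Local operators therefore have their usual mapping properties on the spaces $\ell^qH^k$, also with polynomial or small exponential weights. The commutator of $D$ with a local operator has exponentially decaying coefficients.

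### 3.3. Modulation

Given a center $y(t)$, we regard the fields as functions of $x'=x-y(t)$. Fix a small $\gamma>0$ and set

$$
\mathfrak e(t,x')^2=\int e^{-\gamma|x'-x''|}\big(|\Pi|^2+|W|^2\big)(t,x'')\,dx'',\qquad \mathfrak e_0(t)=\mathfrak e(t,0).
$$

**Lemma 3.1.** *There are a Lipschitz curve $y$ and a gauge such that $u=(\psi,\alpha)=(\phi-\Phi,A-A^0)$ satisfies*

$$
\operatorname{Im}(\mathcal Bu)_2=0,\qquad\langle u,\mathcal T\rangle=0,\qquad \|u\|_{H^1}\lesssim\varepsilon,\qquad |u|_{H^1}\lesssim\mathfrak e .
$$

*Proof.* The stability corollary of [Zh] applies to degree-one configurations with $A\in L^p$ for some $2<p<\infty$ and $\|W\|$ small. It provides a vortex with $\|\alpha\|_{H^1}+\|\psi\|\lesssim\|W\|$. The Coulomb gauge meets the $L^p$ condition, because $B\in L^2$, $B+\operatorname{curl}J\in L^1$ and $J=\operatorname{Im}(\bar\phi\,\mathbf D\phi)\in L^2+L^{4/3}$. Since $D_+\psi=w+i\alpha\phi$, we also get $\|D\psi\|\lesssim\varepsilon$.

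The implicit function theorem, applied to gauge transformations in $H^2$ and to translations, gives the two constraints as in [St]. In temporal gauge the fields are Lipschitz in $t$ with values in $L^2$. Hence $y$ is Lipschitz, and so is $u$ with values in $L^2$.

Finally,

$$
W=\mathcal Bu+q(u),\qquad q(u)=(-i\alpha\psi,\tfrac12|\psi|^2).
$$

Thus $u=\mathcal B^*M^{-1}(W-q(u))$. The last bound follows by estimating this identity with exponential weights and absorbing $q(u)$. ∎

Write $A_0=\mathfrak a-\dot y\cdot A^0$. In the variables $(t,x')$,

$$
\begin{aligned}
(\partial_t-\dot y\cdot D)u&=\Pi+\dot y\,\mathcal T+\mathcal B^*(0,i\mathfrak a)+(i\mathfrak a\psi,0),\\
(\partial_t-\dot y\cdot D)\Pi&=-\mathcal Lu+N(u)+O(\mathfrak e^3).
\end{aligned}\tag{3.3}
$$

The error is measured in $|\cdot|_{H^{-1}}$. With $(w_1,h_1)=\mathcal Bu$, the quadratic term is

$$
N(u)=-\mathcal B^*q(u)-(i\bar\alpha w_1+\psi h_1,\ i\bar\psi w_1).
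$$

Gauss' law and the gauge condition give

$$
M_2\mathfrak a=\operatorname{Im}(\bar\psi\Pi_1)-\mathfrak a\operatorname{Re}(\bar\Phi\psi)-\operatorname{Im}([\mathcal B,\dot y\cdot D]u)_2,
$$

so $|\mathfrak a|_{H^1}\lesssim\mathfrak e^2$.

Decompose $\Pi=p-v\mathcal T$ with $p\perp\mathcal T$ and $v\in\mathbb C$, and set $\mathbf u=(u,p)$. Projecting (3.3), we obtain

$$
\partial_t\mathbf u=(p,-\mathcal Lu)+\dot y\cdot D\mathbf u+\mathbf n_2(\mathbf u,\mathbf u)+\mathbf n',\qquad
|\mathbf n'|_{\mathcal H^{-1}}\lesssim\mathfrak e^3+|v|\,\mathfrak e\,e^{-\gamma|x'|}.\tag{3.4}
$$

Here $\mathbf n_2:\mathcal H\times\mathcal H\to\mathcal H^{-1}$ is a time-independent bilinear map built from products and local operators. The $\mathcal T$ components of (3.3) show that $\dot y-v$ and $\dot v$ are localized quadratic forms in $\mathbf u$, up to $O(\mathfrak e_0^3+|v|\mathfrak e_0)$. In particular $|\dot y|\lesssim\mathfrak e_0\lesssim\varepsilon$.

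Away from the vortex we multiply first components by $e^{-i\theta}$. Up to errors $O(e^{-c|x'|})$, this turns $D$ into $\nabla$ and $\mathcal L$ into $1-\Delta$. It also turns $\partial_t-\dot y\cdot D$ into the time derivative at fixed $x$.

## 4. Linear theory

### 4.1. Spectral theory

**Proposition 4.1** ([L1]).

(i) *On radial functions, $M_2$ has exactly one eigenvalue $\lambda^2\in[0.7774,0.7775]$, with normalized eigenfunction $\psi_0$. The equation $M_2f=f$ has no nonzero bounded radial solution.*

(ii) *Let $\mathcal Y=\mathcal B^*(0,\psi_0)$. There is a regular solution $\mathcal G=(e^{i\theta}g_1,ie^{i\theta}g_2)$ of $\mathcal L\mathcal G=4\lambda^2\mathcal G$, with $g_1,g_2$ real and radial, such that $\langle N(\mathcal Y),\mathcal G\rangle\ne0$.*

Part (i) is Theorem 1.1 of [L1] together with the absence of a threshold resonance proved there. Part (ii) is the Fermi Golden Rule $D_1<0$ of [L1, Proposition 4.3]; see also [L3, Section 9]. The function $\mathcal G$ and its derivatives are $O(r^{-1/2})$.

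In an angular sector $m\neq0$, the Birman–Schwinger operator of $M_2-1=-\Delta-2B_0$ is positive and of infinite rank. Its trace is $|m|^{-1}\int_0^\infty B_0\,r\,dr=1/|m|$, so its norm is less than $1$. These sectors therefore contain no eigenvalue below $1$ and no decaying threshold solution. There are no embedded eigenvalues, by [Ka].

**Lemma 4.2.** *For $\kappa,\Lambda>0$ there is $C$ such that, for all $Y\in H^1$ with $Y\perp\psi_0$ and all $|\tau|\le\Lambda$,*

$$
\|\langle x\rangle^{-2}Y\|\le\kappa\|\nabla Y\|+C\|(M_2-\tau^2)Y\|_{H^{-1}} .
$$

*Proof.* Otherwise compactness yields $Y\neq0$ with $\nabla Y\in L^2$, $Y\perp\psi_0$ and $M_2Y=\tau^2Y$. If $\tau^2\ne1$, the equation gives $Y\in H^{-1}$, hence $Y\in L^2$, which is impossible. If $\tau^2=1$, the radial part of $Y$ is bounded and its other angular components decay. This has also been excluded. ∎

The operator $M_1\ge1$ does have threshold resonances, since $D_+$ annihilates both $\Phi$ and

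$$
\mathfrak r:=\Phi/(x_1+ix_2)=U/r .
$$

Neither occurs for equivariant perturbations. Put $\mathcal R=\mathcal B^*(\mathfrak r,0)$. Fix a radial $g_0\in C_c^\infty$ with $\langle\mathfrak r,g_0\rangle=1$, and define the amplitudes

$$
z(u)=\lambda^{-2}\langle(\mathcal Bu)_2,\psi_0\rangle,\qquad \mathfrak c(u)=\langle(\mathcal Bu)_1,g_0\rangle .
$$

For $\mathbf v=(u,p)\in\mathcal H$ with $u,p\perp\mathcal T$, define the *kinetic energy*

$$
d(\mathbf v)=d'+d'',\qquad d'=\langle(\mathcal L-1)P_cu,u\rangle,\qquad d''=\langle(1-\mathcal L^{-1})P_cp,p\rangle .
$$

Here $P_c$ projects onto the continuous spectral subspace. We apply $z$ and $\mathfrak c$ to $\mathbf v$ componentwise.

**Lemma 4.3.**

(a) *$D\mathbf v=\mathbf g+\mathbf g'$, where $\|\mathbf g\|^2_{\mathcal H^{-1}}\lesssim d$ and $|\mathbf g'|_{\mathcal H^{-1}}(x)\lesssim\langle x\rangle^{-2}\|e^{-\gamma|\cdot|}\mathbf v\|_{\mathcal H}$.*

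(b) *For all $\kappa,K>0$,* 
$$\|\mathbf v-z(\mathbf v)\mathcal Y-\mathfrak c(\mathbf v)\mathcal R\|_{\mathcal H(B_K)}\le\kappa\|\mathbf v\|_{\ell^4\mathcal H}+C_{\kappa,K}\,d^{1/2}.$$

(c) *$\|\mathbf v\|^4_{\ell^4\mathcal H}\lesssim|z(\mathbf v)|^4+|\mathfrak c(\mathbf v)|^4+\|\mathbf v\|_{\mathcal H}^2\,d$.*

*Proof.* We treat $p$. The argument for $u$ is the same with one more derivative. Write $p=\mathcal B^*Y$ with $Y=M^{-1}\mathcal Bp$. Let $Y_c$ be the part of $Y_2$ orthogonal to $\psi_0$, and put $\eta=D_+Y_1$. Then

$$
d''=\|\eta\|^2+\langle(M_2-1)Y_c,Y_c\rangle .
$$

Lemma 4.2 with $\tau=1$ gives $\|\nabla Y_c\|^2+\|\langle x\rangle^{-2}Y_c\|^2\lesssim d''$. Together with the Gagliardo–Nirenberg inequality, this settles the contribution of $Y_2$.

For $Y_1$, solve $D_+Y^0=\eta$ on $B_1$ with $Y^0$ supported in $B_2$ and $\|Y^0\|_{H^1}\lesssim\|\eta\|$. On $B_1$ the function $(Y_1-Y^0)/\Phi$ is holomorphic except for at most a simple pole at $0$. Hence

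$$
Y_1=c'\mathfrak r+Y^0+\Phi f,
$$

where $f$ is holomorphic in $B_1$ and $\partial_+f=(\eta-D_+Y^0)/\Phi$. Since $f\in L^2+L^4$, we get $\|\nabla f\|\lesssim\|\eta\|$. Now (a) follows from $D\mathfrak r=O(r^{-2})$.

Splitting $f$ at an optimally chosen frequency gives

$$
\|f\|_{L^4}\lesssim|c'|+\|Y_1\|_{H^1}^{1/2}\|\eta\|^{1/2}.
$$

Moreover $\|f\|_{L^2(B_K)}\le\kappa\|f\|_{L^4}+C_{\kappa,K}\|\nabla f\|$. Finally, $\mathfrak c(p)-c'$ is bounded by a local norm of $Y^0+\Phi f$. These three facts give (b) and (c). ∎

### 4.2. Linear evolution

Fix a smooth even Fourier multiplier in time that equals $1$ near $\{\pm\lambda,\pm1\}$ and is supported within distance $0.01$ of this set. We denote its action by $f\mapsto f^\flat$, and set $f^\sharp=f-f^\flat$. Since $\lambda\approx0.88$,

$$
(f^\flat g^\flat)^\flat=0,\qquad\text{and } f^\flat g^\flat k^\flat\text{ has no time frequencies near }0 .\tag{4.1}
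$$

**Lemma 4.4.** *Let $\mathbf v=(u,p)\perp\mathcal T$ be compactly supported in time and solve $\partial_t\mathbf v=(p,-\mathcal Lu)+\mathbf f$. Then, with $\|\mathbf f\|=\|\mathbf f\|_{L^2_t\mathcal H^{-1}}$,*

$$
\int d\,dt\lesssim\min\Big(\int d'\,dt,\int d''\,dt\Big)+\|\mathbf f\|^2,\qquad \|\mathbf v^\sharp\|^2_{L^2_t\mathcal H}\lesssim\int d\,dt+\|\mathbf f\|^2 .
$$

*Proof.* For the first bound, integrate $\frac d{dt}\operatorname{Re}\langle(1-\mathcal L^{-1})P_cu,p\rangle$ in time. For the second, note that $d$ controls the spectral part $\mathcal L\ge1+c$ of $\mathbf v$. On the remaining part, for small $c$, the frequencies of the linear flow are separated from the support of the multiplier $\sharp$. There we solve the equation by Fourier transform in time. ∎

Let $\Theta_0$ be the quadratic part of $\Theta$ at the vacuum. It is obtained by substituting $\partial_j\psi-i\alpha_j$, $p$, $\operatorname{curl}\alpha$ and $\operatorname{Re}\psi$ for $\mathbf D_j\phi$, $\Pi$, $B$ and $s$. In the next lemma $u$ and $p$ are viewed as $\mathbb R^4$-valued.

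**Lemma 4.5.** *Let $\mathbf v=(u,p)$ be compactly supported in time and solve $\partial_t\mathbf v=(p,(\Delta-1)u)+\mathbf f$. Put $g=\operatorname{Im}\psi-\operatorname{div}\alpha$ and $g'=\operatorname{Im}p_1-\operatorname{div}p_2$. For $|n|\le1$,*

$$
\iint\Theta_0^{\mu\nu}n_\mu n_\nu=\|n_0p-n_j\partial_ju\|^2+\langle\mathbf f,\mathcal K\mathbf v\rangle+O\big(\|g\|\|\nabla u\|+\|g\|^2+|n_0|\,\|g'\|_{L^2H^{-1}}\|u\|_{L^2H^1}\big).
$$

*Here $\mathcal K$ is a constant matrix that pairs $f_1$ with $p$ and $f_2$ with $u$.*

*Proof.* For two components of $u$ put $\Lambda(u^a,u^b)=\int(u^au^b+\nabla u^a\cdot\nabla u^b-p^ap^b)\,dx$, and let $\Lambda=\sum_a\Lambda(u^a,u^a)$. If $g=g'=0$, integration by parts gives

$$
\int\Theta_0^{00}=\|p\|^2+\tfrac12\Lambda,\qquad \int\Theta_0^{0j}=-\int p\cdot\partial_ju,
$$

$$
\int\Theta_0^{jk}=\int\partial_ju\cdot\partial_ku+\Lambda(\alpha_j,\alpha_k)-\tfrac12\delta_{jk}\Lambda .
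$$

The last formula uses

$$
\int\operatorname{div}\alpha\,(\partial_j\alpha_k+\partial_k\alpha_j)=\int\big(\partial_j\alpha\cdot\partial_k\alpha+\nabla\alpha_j\cdot\nabla\alpha_k-\delta_{jk}(\operatorname{curl}\alpha)^2\big).
$$

Nonzero $g$ and $g'$ produce the stated errors. Finally, the equations give $\int\Lambda(u^a,u^b)\,dt=\iint(u^af_2^b+f_1^ap^b)$. ∎

### 4.3. The Fermi Golden Rule for the resonance

The two components of $\mathcal R$ are

$$
\psi=-D_-\mathfrak r=2aUr^{-2}e^{-i\theta},\qquad \alpha=iU^2r^{-1}e^{-i\theta}.
$$

Therefore

$$
N(\mathfrak c\mathcal R)=\mathfrak c^2\,\mathcal B^*(S,0)+|\mathfrak c|^2N',\qquad S=i\alpha\psi=-2aU^3r^{-3}e^{-2i\theta},\tag{4.2}
$$

where $N'$ is equivariant.

**Lemma 4.6.** *There is a regular solution $G=e^{-2i\theta}g(r)$ of $M_1G=4G$, with $G,DG=O(r^{-1/2})$, such that $\langle S,G\rangle>0$.*

*Proof.* Let $j$ be the regular solution of

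$$
j''+\frac{3+2a}{r}\,j'+3j=0,\qquad j(0)=1,
$$

and take $g=r^2j'/U$. We have $D_\pm(e^{im\theta}f)=e^{i(m\pm1)\theta}(f'\mp(m-a)f/r)$. This gives $D_+G=-3e^{-i\theta}r^2j/U$ and then $D_-D_+G=-3G$. Moreover

$$
\langle S,G\rangle=4\pi\int_0^\infty j\,d\mathcal F,\qquad \mathcal F:=aU^2,
$$

and $\mathcal F$ increases from $0$ to $1$. In the rest of the proof $t=r^2/8$.

*Step 1: a lower bound for $\mathcal F$.* Put $k=1-U^2$. We claim that $k\ge b^{3/2}$. The difference vanishes at $0$ and at $\infty$, and

$$
(k-b^{3/2})'=\tfrac34r\sqrt b\,k\,(1-X),\qquad X=\frac{8U^2\sqrt b}{3r^2k}.
$$

At a negative minimum we would have $X=1$ and $X'\le0$. But where $X=1$,

$$
\tfrac r2(\log X)'=\frac bk-1-\frac{1-k}{3\sqrt b}.
$$

The right side is strictly decreasing in $k\in(0,b^{3/2}]$. At $k=b^{3/2}$ it equals $(2+b^{3/2}-3\sqrt b)/(3\sqrt b)\ge0$. So $X'>0$ at a negative minimum, and the claim follows.

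Hence $b'\le-\frac r2b^{3/2}$, which gives $b\le(1+t)^{-2}$. It follows that

$$
U^2=\exp\Big(-2\int_r^\infty b\,\frac{dr}{r}\Big)\ge\frac t{1+t}\,e^{1/(1+t)},
$$

and therefore

$$
\mathcal F\ge t^2\,\frac{2+t}{(1+t)^3}\,e^{1/(1+t)}\ge1.44\,t^2\qquad(0\le t\le\tfrac12).
$$

*Step 2: a lower bound for $j$ near $0$.* Let $j_*=2J_1(\sqrt3r)/(\sqrt3r)$, the solution for $a=0$. Its power series gives

$$
j_*\ge P(t):=1-3t+3t^2-\tfrac32t^3\ge\tfrac1{16}\qquad(t\le\tfrac12).
$$

We have $(r^3(j'j_*-jj_*'))'=-2ar^2j'j_*$, and $j'<0$ as long as $j>0$. Thus $j\ge j_*\ge P$ for $t\le\frac12$.

*Step 3: a global lower bound for $j$.* Put $x=\sqrt3r$ and $\kappa=x/(3+2a)$, and write $j=\varrho\cos\beta$, $-j_x=\varrho\sin\beta$. Then

$$
\beta_x=1-\kappa^{-1}\sin\beta\cos\beta,\qquad(\log\varrho)_x=-\kappa^{-1}\sin^2\beta .
$$

Since $B_0$ is decreasing, $ra'\le2a$, and so $0<\kappa_x\le\frac13$. It follows that $\beta_x>0$, because at a first zero of $\beta_x$ we would have $\beta_{xx}=\kappa_x/\kappa>0$.

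With $\beta$ as the variable,

$$
\frac{d\kappa}{d\beta}\le\frac1{3(1-\kappa^{-1}\sin\beta\cos\beta)},\qquad\frac{d\log\varrho}{d\beta}=-\frac{\sin^2\beta}{\kappa-\sin\beta\cos\beta}.
$$

Equality holds in the first relation for $j_*$, and its right side is decreasing in $\kappa$ for $\beta<\pi/2$. So $\kappa\le\kappa_*$ for $\beta\in[0,\pi]$. The second relation then gives

$$
\varrho(\pi)\le\varrho_*(\pi)=|\min j_*|=0.1322\ldots
$$

The function $j$ decreases until $\beta=\pi$, and $\varrho$ is nonincreasing. Hence $j\ge-0.133$ everywhere.

*Step 4.* Since $P'<0$ and $\int_0^{1/2}t^2(-P')\,dt=\frac{19}{320}$, integration by parts yields

$$
\int j\,d\mathcal F\ge1.44\cdot\tfrac{19}{320}+\big(\tfrac1{16}+0.133\big)\cdot0.36-0.133>0.02 .\qquad∎
$$

## 5. Bounds for the stress-energy tensor at large scales

In this section we use the fixed coordinates $(t,x)$. Fix a unit vector $\omega$ and write $\xi=x\cdot\omega$, $x_\perp=x\cdot\omega^\perp$. For a weight $1\le\vartheta(x_\perp)\le2$, set

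$$
(e,\mathfrak p,\mathfrak q)(t,\xi)=\int\vartheta\,(\Theta^{00},\Theta^{0\omega},\Theta^{\omega\omega})\,dx_\perp .
$$

When $\vartheta=1$, the conservation laws provide a Lipschitz function $\Psi_\omega$ with

$$
\partial_\xi^2\Psi_\omega=e,\qquad\partial_t\partial_\xi\Psi_\omega=-\mathfrak p,\qquad\partial_t^2\Psi_\omega=\mathfrak q .
$$

Below, $n$ is a bounded covector in the span of $dt$ and $d\xi$.

### 5.1. Approximate convexity

**Lemma 5.1.** *Let $k\ge1$ be large, let $|\vartheta'|\lesssim1/k$, and let $\zeta(t,\xi)$ be a bump function at scale $k$ centered at $(t_1,\xi_1)$. Suppose that for $|t-t_1|\le k$ the energy in the strip $|\xi-\xi_1|\le10k$ is at most $m\ll1$. Then*

$$
\iint\zeta^2\vartheta\,\Theta(n,n)\ge-Ck\big(m(k^{-1}+m^{1/2})+e^{-ck}\big).
$$

*Proof.* The vortex lies at distance at least $8k$ from the support of $\zeta$. On this support $\sup\mathfrak e^2$ and $\int\mathfrak e^2dx$ are $O(m+e^{-ck})$. By (3.3), the field $\zeta\vartheta^{1/2}(u,\Pi)$ satisfies the hypotheses of Lemma 4.5. The local norms of $\mathbf f$, $g$ and $g'$ are $O(\mathfrak e^2+\mathfrak e/k+e^{-c|x'|})$. Replacing $\zeta^2\vartheta\,\Theta$ by $\Theta_0$ of this field costs $O(\mathfrak e^3+\mathfrak e^2/k+e^{-c|x'|})$. ∎

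**Proposition 5.2.**

(i) *On every disc of radius $S\ge1$, the function $\Psi_\omega$ is within $CS^{6/7}$ of a convex function.*

(ii) *Let $L\ge1$. Let $0\le F_0(t,\xi)\le1$ be supported in a disc of radius $CL$, with $|\nabla F_0|\lesssim1/L$. Let $1\le\vartheta(t,x)\le2$ satisfy $|\partial^j\vartheta|\lesssim L^{-j}$ for $j\le2$. Then*

$$
\iint F_0\,\vartheta\,\Theta(n,n)\ge-CL^{14/15}.
$$

*Proof.* We may assume that $S$ and $L$ are large. First let $\vartheta=\vartheta(x_\perp)$ vary at scale $L\ge S$. Work on a disc of radius $2S$, and let $\mathfrak M$ bound the energy in the corresponding strip. We have

$$
e_t+\mathfrak p_\xi=g_0,\qquad \mathfrak p_t+\mathfrak q_\xi=g_1,\qquad\partial_tg_0=-\partial_\xi g_1+g_2,
$$

where $\|g_0\|_{L^1_\xi}+\|g_1\|_{L^1_\xi}+L\|g_2\|_{L^1_\xi}\lesssim\mathfrak M/L$. Correct $\mathfrak p$ and $\mathfrak q$ by primitives in $\xi$ of these errors, averaged over the base point. We obtain a function $\Psi$ with $|\nabla\Psi|\lesssim1$ and

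$$
\Psi_{\xi\xi}=e,\qquad \nabla^2\Psi=\begin{pmatrix}\mathfrak q&-\mathfrak p\\-\mathfrak p&e\end{pmatrix}+O(\mathfrak M/L).
$$

For $\vartheta=1$ there is no error term.

Put $K=S^{6/7}$ and $k=K^{1/3}$. Let $\Psi_k$ be the mollification of $\Psi$ with a normalized kernel $\zeta^2$ at scale $k$, and set

$$
\Psi^*(t,\xi)=\max_{\xi'}\Big[\Psi_k(t,\xi')-\frac{(\xi'-\xi)^2}{2K}\Big].
$$

The maximum is attained at some $\xi'=\xi_1$ with $|\xi_1-\xi|\lesssim K$, and $|\Psi^*-\Psi|\lesssim K$. Maximality gives

$$
\Psi_k(t,\xi_1+\delta)+\Psi_k(t,\xi_1-\delta)-2\Psi_k(t,\xi_1)\le\delta^2/K .
$$

Take $\delta=100k$ and use finite speed of propagation. The hypothesis of Lemma 5.1 then holds at $(t,\xi_1)$ with $m=Ck/K$. Hence

$$
\nabla^2\Psi_k(t,\xi_1)\ge-C(K^{-4/3}+\mathfrak M/L).
$$

A translate of $\Psi_k$ touches $\Psi^*$ from below at $(t,\xi)$ with this Hessian. This holds at every point, so $\nabla^2\Psi^*$ satisfies the same lower bound in the sense of distributions. Therefore, on the disc of radius $S$, the function $\Psi$ is within $C(S^{6/7}+S^2\mathfrak M/L)$ of a convex function. This proves (i).

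For (ii), take $S=L^{14/15}$ and a partition of unity in $(t,\xi)$ at scale $S$. Freezing the $(t,\xi)$-dependence of $F_0\vartheta$ on each piece costs $O(S)$ in total. After two integrations by parts, each piece contributes at least $-C(S^{6/7}+S^2\mathfrak M/L)$. There are $O(L^2/S^2)$ pieces, and $\sum\mathfrak M\lesssim L/S$. Summing gives (ii). ∎

### 5.2. The limiting velocity and the no-return estimate

By Proposition 5.2(i), the bounded quantity $S^{-1}(\Psi_\omega(SX)-\Psi_\omega(0))$ decreases by at most $C_XS^{-1/7}$ when $S$ is replaced by any $S'\in[S,2S]$. So it converges as $S\to\infty$, locally uniformly in $X$, to a function $\Psi^\infty_\omega$ that is homogeneous of degree one.

In particular the measures $t\,e(t,t\xi)\,d\xi$ converge weakly. Any limit point of $\omega\cdot y(t)/t$ is an atom of the limit that carries more than half of the energy. Such an atom is unique. Therefore

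$$
y(t)/t\to v_\infty,\qquad |v_\infty|\lesssim\varepsilon .
$$

We now pass to the Lorentz frame moving with velocity $v_\infty$ and apply Lemma 3.1 again. The old and new world lines stay a bounded distance apart, since both locate the concentration of the scalar $s^2$. **From now on we may thus assume that $y(t)/t\to0$.**

**Proposition 5.3.** *Let $G(t,x)$ be supported in a ball of radius $L\ge1$, with $|\partial^iG|\le L^{-i}$ for $i\le2$. For $\mu\in\{0,1,2\}$ and $j\in\{1,2\}$,*

$$
\limsup_{t_0\to\infty}\Big|\iint G(t-t_0,x-y(t_0))\,\Theta^{\mu j}\Big|\lesssim L^{1-1/30},
$$

*with a constant independent of the position of the ball. Moreover,*

$$
\limsup_{t_0\to\infty}\ \sup_{|t|\le L}|y(t_0+t)-y(t_0)|\lesssim L^{99/100}.
$$

*Proof.* Let $t_1=t_0+O(1)$ and $\xi_1=\omega\cdot y(t_0)+O(1)$, and set

$$
\Delta(S)=\frac{\Psi_\omega(t_1+S,\xi_1)+\Psi_\omega(t_1-S,\xi_1)-2\Psi_\omega(t_1,\xi_1)}S=\int\Big(1-\frac{|t-t_1|}S\Big)_+\mathfrak q(t,\xi_1)\,dt .
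$$

Proposition 5.2(i) gives $\Delta(S)\le\Delta(S')+CS^{-1/7}$ for $S\le S'\le2S$. Hence $\Delta(4L)\le\Delta(t_1/2)+CL^{-1/7}$. Since $\xi_1=o(t_1)$ and $\Psi_\omega^\infty(\cdot,0)$ is linear on $(0,\infty)$, we have $\Delta(t_1/2)\to0$.

Average in $\xi_1$. We obtain a weight $F_0$ as in Proposition 5.2(ii), bounded below on the support of the translated $G$, such that

$$
\iint F_0\,\Theta^{\omega\omega}\le CL^{6/7}+o(1).
$$

Apply Proposition 5.2(ii) with $\vartheta=\frac32\pm cG/F_0$. This gives

$$
\Big|\iint G\,\Theta(n,n)\Big|\le C\iint F_0\,\Theta(n,n)+CL^{14/15}.
$$

Taking $n=d\xi$, for three directions $\omega$, bounds every $\Theta^{jk}$. Taking $n=d\xi\pm L^{-1/30}dt$ and combining the two inequalities bounds $\Theta^{0\omega}$.

For the last claim, put $L'=L^{99/100}$. Test the conservation of energy with a cut-off to $|x-y(t_0)|\lesssim L'$, times a cut-off in time with transitions at scale $L'$. By the first claim, the averaged energy in this disc changes by $O\big((L/L')\,L'^{-1/30}\big)$ over times $|t|\le L$. This is small for large $L$, so the vortex remains within $O(L')$ of $y(t_0)$. ∎

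## 6. The virial estimate

### 6.1. Setup

Fix parameters $1\ll R\ll T\ll t_0$, and translate $(t_0,y(t_0))$ to the origin. Set $\sigma=1/400$ and

$$
\ell(t)=\max\big\{(R^2+|t|)^{1/2},\ 4|y(t)|,\ T^{-2\sigma}|t|\big\},\qquad\rho=\max(\ell,|x|).
$$

We speak of regime I, II or III according to which entry attains the maximum. The multiplier is

$$
X=\ell^{\sigma-1}\mathfrak f(|x|/\ell)\,x .
$$

Here $\mathfrak f>0$ is smooth, equals $1$ on $[0,1]$, is a multiple of $r^{\sigma-1}$ on $[2,\infty)$, and satisfies $\sigma-1\le r\mathfrak f'/\mathfrak f\le0$. Then $\nabla X$ is symmetric and comparable to $\rho^{\sigma-1}I$.

Let $\chi_T>0$ be a smooth function of $|(t,x)|/T$ that equals $1$ on $[0,1]$ and is the power $-10$ on $[2,\infty)$. Define

$$
\mathfrak w=\chi_T\,\rho^{\sigma-1},\qquad\mathfrak w_0(t)=\mathfrak w(t,y(t)).
$$

Use a dyadic partition of unity in $\rho$ and in $|(t,x)|/T$. In the region $|x|\ge\ell/2$, also write the positive matrix $\nabla X$ as a smooth combination of rank-one matrices. We obtain

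$$
\chi_T\nabla X=\sum_j\mathfrak w_j\zeta_j^2H_j,\qquad\sum_j\zeta_j^2\simeq1 .
$$

The supports overlap boundedly. On the support of $\zeta_j$ we have $\mathfrak w\simeq\mathfrak w_j$ and $\rho\simeq\rho_j$, for constants $\mathfrak w_j,\rho_j$. There are two kinds of pieces.

- *Core pieces* have $H_j=I$ and are supported in $|x|\le\ell$. For $|x|\le\ell/2$ they depend on $x$ only through $\chi_T$.
- *Exterior pieces* have $H_j=\omega_j\otimes\omega_j$ and are supported in $|x|\ge\ell/2$.

In the variables $(t,x')$,

$$
|\nabla^k\zeta_j|\lesssim\rho^{-k},\qquad|\partial_t\zeta_j|\lesssim\min\big\{\rho^{-1},\ \rho^{-2}+(|\dot y|+T^{-2\sigma})\rho^{-1}+T^{-1}\big\}.\tag{6.1}
$$

Let $\mathbf u_j=P^\perp(\zeta_j\mathbf u)$, and let $\mathbf f_j$ be its source term in the sense of Lemma 4.4. The projection changes $\zeta_j\mathbf u$ only by $O(e^{-c\rho_j}+T^{-1})$. We define

$$
\mathcal S=\int\mathfrak w_0|v|^2dt+\sum_j\mathfrak w_j\int d(\mathbf u_j)\,dt,\qquad\mathcal Q=\iint\mathfrak w\,\mathfrak e^4,
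$$

$$
\mathfrak s(t)=\mathfrak w_0|v|^2+\int\mathfrak w\,\mathfrak e^4dx,\qquad\mathcal E=\int\ell^{(\sigma-3)/2}\,\mathfrak s^{1/2}dt+R^{\sigma-2}+T^{-\sigma}.
$$

All of these are finite. By the Cauchy–Schwarz inequality and the definition of $\ell$,

$$
\iint\mathfrak w\,\mathfrak e^2\big(\rho^{-2}+T^{-2\sigma}\rho^{-1}+T^{-1}\big)+\int\mathfrak w_0\big(\ell^{-2}\mathfrak e_0+T^{-2\sigma}\ell^{-1}+T^{-4\sigma}+e^{-c\ell}\big)\,dt\lesssim\mathcal E .\tag{6.2}
$$

**Proposition 6.1.** *If $\varepsilon$ is small, $R$ is large, $T\ge T(R)$ and $t_0\ge t_0(R,T)$, then $\mathcal S\lesssim\mathcal Q+\mathcal E$.*

### 6.2. Error terms

We call a quantity *negligible* if, for every $\kappa>0$, it is bounded by $\kappa\mathcal S+C_\kappa(\mathcal Q+\mathcal E)$ once $\varepsilon\le\varepsilon(\kappa)$. A term attached to the piece $j$ is called negligible if the sum over $j$ of its absolute values, with weights $\mathfrak w_j$, is negligible.

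By (3.4) and (6.1),

$$
\sum_j\mathfrak w_j\|\mathbf f_j\|^2\lesssim\mathcal Q+\varepsilon^2\mathcal S+\mathcal E,
$$

so $\|\mathbf f_j\|^2$ is negligible. We can recover $\mathbf u$ from the $\zeta_j\mathbf u$. Commuting a cut-off with $\sharp$ or with $D$ costs a factor $\rho^{-1}$. Hence Lemmas 4.4 and 4.3(a) give

$$
\iint\mathfrak w\,|\mathbf u^\sharp|_{\mathcal H}^2\lesssim\mathcal S+\mathcal Q+\mathcal E,\qquad|D\mathbf u|_{\mathcal H^{-1}}\lesssim\mathfrak g+\langle x'\rangle^{-2}\mathfrak e_0,\qquad\iint\mathfrak w\,\mathfrak g^2\lesssim\mathcal S+\mathcal E,\tag{6.3}
$$

for some function $\mathfrak g$. In particular,

$$
\iint_{|x|\ge\ell/2}\mathfrak w\,\big(\rho^{-1}\mathfrak e\,|Du|+\rho^{-2}\mathfrak e^2\big)\quad\text{is negligible.}\tag{6.4}
$$

Let $\mathcal P$ be the sharp projection onto time frequencies $|\tau|<1$.

**Lemma 6.2.** *The following terms are negligible.*

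(a) *The space-time pairings $\langle\mathbf f_j,\mathcal K\mathbf u_j\rangle$ and $\langle\mathbf f_j,\mathcal P\mathcal K\mathbf u_j\rangle$, where $\mathcal K$ is a local operator from $\mathcal H$ to the dual of $\mathcal H^{-1}$.*

(b) *The integrals $\iint\zeta_j^2\,\mathcal C(\mathbf u,\mathbf u,\mathbf u)$, where $\mathcal C$ is a time-independent trilinear density built from products and local operators and bounded locally on $\mathcal H^3$.*

(c) *Terms bounded by $\iint\zeta_j^2\big(\mathfrak e^4+|v|\mathfrak e^2e^{-\gamma|x'|}\big)$.*

*Proof.* Part (c) follows from the Cauchy–Schwarz inequality.

In the rest of the proof, norms of $\mathbf u$, $\mathfrak e$ and $v$ are taken over the support of $\zeta_j$, with rapidly decaying tails. The tails can be summed because $\mathfrak w$ varies polynomially. Put $Q_j=\|\mathfrak e\|_{L^4}^4$ and $m_j=\|\mathfrak e\|_{L^2}^2$. We write $S_j$ for any quantities such that $\sum\mathfrak w_jS_j\lesssim\mathcal S+\mathcal Q+\mathcal E$.

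For (b), insert $\mathbf u=\mathbf u^\flat+\mathbf u^\sharp$. The terms containing $\mathbf u^\sharp$ are $O(S_j^{1/2}Q_j^{1/2})$ by (6.3). By (4.1), the remaining term can be integrated by parts in time. It is $O(\rho_j^{-1}m_j^{1/2}Q_j^{1/2})$. Both bounds are negligible.

For (a), let $\mathbf G$ be the second factor of the pairing. The projection $\mathcal P$ is bounded on $L^2_t$ and $L^4_t$ with values in the spaces used here. Measuring $\mathbf G$ locally in the dual of $\mathcal H^{-1}$, Lemma 4.4 gives

$$
\|\mathbf G^\sharp\|_{L^2}\lesssim S_j^{1/2},\qquad\|\mathbf G\|_{L^4}\lesssim Q_j^{1/4},\qquad\|\mathbf G\|_{L^2}\lesssim m_j^{1/2}.
$$

By Lemma 4.3(a) we also have $D\mathbf G=\mathbf G_1+\mathbf G_2$, where, with one derivative less,

$$
\|\mathbf G_1\|_{L^2}\lesssim S_j^{1/2},\qquad \|\langle x'\rangle^{3/4}\mathbf G_2\|_{L^4_tL^2_x}\lesssim Q_j^{1/4}.
$$

For exterior pieces $\mathbf G_2$ is exponentially small. We now split $\mathbf f_j$ into four parts.

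1. For $\zeta_j\mathbf n_2(\mathbf u^\flat,\mathbf u^\flat)$, property (4.1) lets us replace $\zeta_j\mathbf G$ by $(\zeta_j\mathbf G)^\sharp$. The contribution is $O\big(Q_j^{1/2}(S_j^{1/2}+\rho_j^{-1}m_j^{1/2})\big)$.

2. The rest of $\zeta_j(\mathbf n_2+\mathbf n')$ has $L^{4/3}$ norm $O(S_j^{1/2}Q_j^{1/4})$. Its contribution is $O(S_j^{1/2}Q_j^{1/2})$.

3. In the transport term $\zeta_j\,\dot y\cdot D\mathbf u$ we move $D$ onto $\zeta_j\mathbf G$. Since $\|\mathfrak e\|_{L^2_x}\lesssim\varepsilon$ and $\langle x'\rangle^{-3/4}\in L^4$, the contribution is $O\big(\varepsilon S_j+S_j^{1/2}Q_j^{1/2}+S_j^{1/2}\rho_j^{-1}m_j^{1/2}\big)$.

4. The cut-off terms $(\partial_t\zeta_j)\mathbf u$ and $[\mathcal L,\zeta_j]u$, and the terms due to $P^\perp$, are paired with $\mathbf G$ in $L^2$. They are negligible by (6.1)–(6.4). ∎

Below, $\approx$ denotes equality up to negligible terms.

### 6.3. The core pieces

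**Lemma 6.3.** *For a core piece,*

$$
\iint\zeta_j^2\operatorname{tr}\Theta\ \ge\ \pi\int\zeta_j(t,y)^2|v|^2dt+c\int d(\mathbf u_j)\,dt-\text{negligible},
$$

*where $\operatorname{tr}\Theta=\Theta^{11}+\Theta^{22}$.*

*Proof.* We drop the index $j$.

*Step 1: removing the linear term.* We have

$$
\operatorname{tr}\Theta=|\Pi_1|^2+B^2-s^2=|\Pi_1|^2+h^2+(1-|\phi|^2)h .
$$

The vortex equations give $M_2b=1-U^2$. Put $\tilde s=\frac12(|\phi|^2-U^2)$ and test (3.2) with $\zeta^2b(x-y)$. By (6.1) and (6.2), the terms in which a derivative falls on $\zeta$ are negligible. Thus

$$
\iint\zeta^2\operatorname{tr}\Theta\approx\iint\zeta^2\Big[(1+b)\big(|\Pi_1|^2-2h\tilde s\big)+h^2-b|w|^2-(\dot y\cdot\nabla b)\operatorname{Re}(\mathcal B_{\phi,A}\Pi)_2\Big].
$$

*Step 2: the translation mode.* Insert $\Pi=p-v\mathcal T$. The coefficient of $|v|^2$ is

$$
\int(1+b)|\mathcal T_1|^2dx=\pi\int_0^\infty(b+b^2)\,d(U^2)=\pi .
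$$

Indeed, integration by parts gives $\int b\,d(U^2)=1-2\int B_0^2\,r\,dr$ and $\int b^2d(U^2)=2\int B_0^2\,r\,dr$.

The quadratic cross terms have the form $\int\zeta^2\bar v\langle p,g\rangle\,dt$ with $g$ exponentially decaying. Replace $p$ by $\partial_tu$ using (3.4), and integrate by parts in time. Since $\dot v$ is quadratic, Lemma 6.2 shows that these terms are negligible. The same lemma handles all terms of degree at least three.

Next we move $\zeta$ inside the quadratic form. For $|x|\ge\ell/2$, the gauge condition gives

$$
h^2-2h\tilde s=|\partial_-\alpha|^2-|\Phi\psi|^2
$$

to leading order. The commutators are therefore covered by (6.4).

Write $\mathbf u_j=(\mathcal B^*Z,\mathcal B^*Y)$. Then

$$
\partial_tZ=Y+F_1,\qquad\partial_tY=-MZ+F_2,\qquad (F_1,F_2)=M^{-1}\mathcal B\,\mathbf f_j .\tag{6.5}
$$

It remains to bound from below

$$
I=\iint(1+b)\Big(|(\mathcal B^*Y)_1|^2-2\operatorname{Re}\big[(\mathcal B^*Z)_1\overline{\Phi M_2Z_2}\big]\Big)+|M_2Z_2|^2-b|M_1Z_1|^2 .
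$$

*Step 3: diagonalization.* When we use (6.5) and integrate by parts in time, every term containing $F_1$ or $F_2$ is negligible by Lemma 6.2(a). In this way we may make the replacements

$$
(\mathcal B^*Z)_1\overline{\Phi M_2Z_2}\ \to\ (\mathcal B^*Y)_1\overline{\Phi Y_2},\qquad|M_2Z_2|^2\ \to\ |\nabla Y_2|^2+U^2|Y_2|^2 .
$$

Since $(\mathcal B^*Y)_1=-D_-Y_1+\Phi Y_2$, the cross terms cancel. We get $I\approx I_1+I_2$, where

$$
I_1=\iint(1+b)|D_-Y_1|^2-b|M_1Z_1|^2,\qquad I_2=\iint|\nabla Y_2|^2-bU^2|Y_2|^2 .
$$

*Step 4: the resonant component.* Put $\eta=D_+Y_1$. For a real weight $\chi$, integration by parts gives

$$
\int\chi|D_-Y_1|^2=\int\chi|\eta|^2+2\operatorname{Re}\int\bar Y_1\eta\,\partial_-\chi+\int(\Delta\chi+2B_0\chi)|Y_1|^2 .
$$

For $\chi=1+b$ we have $\Delta\chi+2B_0\chi=b$. Hence

$$
\int(1+b)|D_-Y_1|^2=\int a|\eta|^2+2\operatorname{Re}\langle M_1Y_1,bY_1\rangle-\int b|Y_1|^2 .
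$$

By (6.5), the time integrals of $\operatorname{Re}\langle M_1Y_1,bY_1\rangle$, $\int b|M_1Z_1|^2$ and $\int b|\partial_tY_1|^2$ agree up to negligible terms. With a hat denoting the unitary Fourier transform in time,

$$
I_1\approx\iint a|\eta|^2+\iint(\tau^2-1)\,b\,|\hat Y_1|^2\,dx\,d\tau .
$$

By (6.5) again,

$$
(\partial_t^2+M)Y=\partial_tF_2-MF_1 .\tag{6.6}
$$

Pair the first component of (6.6) with $\mathcal PY_1$. Lemma 6.2(a) shows that

$$
\|\mathcal P\eta\|^2+\int_{|\tau|<1}(1-\tau^2)\|\hat Y_1\|^2d\tau
$$

is negligible. So we may replace $\tau^2-1$ by $|\tau^2-1|$ in $I_1$.

The weight $a$ vanishes at the origin, so we still need to control $\eta$ on $B_1$. Let $Y^\perp$ be the part of $\hat Y_1(\tau)$ that is orthogonal to $\ker D_+$ in $L^2(B_2)$. Then $D_+Y^\perp=\hat\eta$, and

$$
\langle\tau\rangle\|Y^\perp\|_{L^2(B_2)}\lesssim\|\hat\eta\|_{L^2(B_2)}+|\tau^2-1|^{1/2}\|\hat Y_1\|_{L^2(B_2)} .
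$$

Testing (6.6) with $Y^\perp$ times a cut-off gives

$$
\|\hat\eta\|^2_{L^2(B_1)}\lesssim\|\hat\eta\|^2_{L^2(B_2\setminus B_1)}+|\tau^2-1|\,\|\hat Y_1\|^2_{L^2(B_2)}+\|\hat{\mathbf f}_j\|^2_{\mathcal H^{-1}} .
$$

Therefore $I_1\ge c\|\eta\|^2-\text{negligible}$.

*Step 5: the component containing the internal mode.* Write $Y_2=z'\psi_0+Y_c$ with $Y_c\perp\psi_0$. Since $x\cdot\nabla U^2=2bU^2$,

$$
2(-\Delta-bU^2)\psi_0=(M_2-\lambda^2)(x\cdot\nabla\psi_0).
$$

So $|z'|^2$ does not appear in $I_2$, and the cross term is

$$
\operatorname{Re}\int\bar z'\,\langle(M_2-\lambda^2)Y_2,\ x\cdot\nabla\psi_0\rangle\,dt .
$$

Use (6.6), move $\partial_t^2+\lambda^2$ onto $z'$, and use (6.6) once more. The cross term is then negligible by Lemma 6.2(a).

To estimate $\iint bU^2|Y_c|^2$, apply Lemma 4.2 for $|\tau|\le\Lambda$ and Lemma 4.4 for $|\tau|>\Lambda$. This gives

$$
\iint bU^2|Y_c|^2\le\tfrac12\|\nabla Y_c\|^2+C\Lambda^{-2}\int d\,dt+C_\Lambda\|\mathbf f_j\|^2 .
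$$

Finally, $d''\le\|\eta\|^2+\|\nabla Y_c\|^2$. Taking $\Lambda$ large and applying Lemma 4.4 completes the proof. ∎

### 6.4. Proof of Proposition 6.1

Conservation of momentum gives $\mathrm V_1+\mathrm V_2+\mathrm V_3=0$, where

$$
\mathrm V_1=\iint\chi_T\,\partial_jX_k\,\Theta^{jk},\qquad\mathrm V_2=\iint\chi_T\,\dot\ell\,\partial_\ell X_j\,\Theta^{0j},\qquad\mathrm V_3=\iint\partial_\mu\chi_T\,X_j\,\Theta^{\mu j}.
$$

*The term $\mathrm V_1$.* For an exterior piece, Lemma 6.2(b),(c) allows us to replace $\Theta$ by $\Theta_0$. Now move $\zeta_j$ inside the quadratic form. Since $\operatorname{Im}\psi=\operatorname{div}\alpha$ in the vacuum frame, each commutator is covered by (6.4). The same is true of the constraint error $g=-\nabla\zeta_j\cdot\alpha$. Lemmas 4.5 and 6.2(a) then give

$$
\iint\zeta_j^2\,\Theta^{\omega_j\omega_j}\approx\|\omega_j\cdot Du_j\|^2 .
$$

Summed over exterior pieces, the matrices $\mathfrak w_j\zeta_j^2\,\omega_j\otimes\omega_j$ dominate $c\sum\mathfrak w_j\zeta_j^2I$. For such pieces $d'(\mathbf u_j)=\|Du_j\|^2$ up to exponentially small terms. Lemmas 4.4 and 6.3 therefore yield

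$$
\mathrm V_1\ge\pi\int\mathfrak w_0|v|^2dt+c\sum_j\mathfrak w_j\int d(\mathbf u_j)\,dt-\text{negligible}.\tag{6.7}
$$

*The term $\mathrm V_2$.* With $\mathcal T^1=\mathcal T$ and $\mathcal T^2=i\mathcal T$, Gauss' law gives the exact formula

$$
\Theta^{0j}=-\operatorname{Re}\big(\bar\Pi\cdot(\mathcal T^j+D_ju)\big)+\operatorname{div}(\alpha_jE).
$$

The field $G=\chi_T\dot\ell\,\partial_\ell X$ is supported in $|x|\le2\ell$. It satisfies

$$
|G|+\ell|\nabla G|\lesssim\mathfrak w_0|\dot\ell|,\qquad G(y)=-(1-\sigma)\,\mathfrak w_0\,(\dot\ell/\ell)\,y .
$$

Let $m=\int\mathfrak e^2$ and $q=\int\mathfrak e^4$, where these integrals and $\|\mathfrak g\|$ are taken over $|x|\le3\ell$. By (6.3),

$$
\int G_j\Theta^{0j}dx=\pi\,G(y)\cdot v+O\Big(\mathfrak w_0|\dot\ell|\big[m^{1/2}\|\mathfrak g\|+q^{1/2}+\ell^{-1}(\mathfrak e_0+m)\big]\Big).
$$

In regime I we have $|\dot\ell|\le1/\ell$, and in regime III we have $|\dot\ell|=T^{-2\sigma}$. In both, the whole expression is negligible by (6.2) and the definition of $\mathcal E$.

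In regime II we have $\dot\ell/\ell=y\cdot\dot y/|y|^2$ and $\dot y=v+O(\mathfrak e_0^2)$. Since $m\lesssim\varepsilon^2$, the error term is again negligible. The main term is at least $-(1-\sigma)\pi\mathfrak w_0|v|^2-C\mathfrak w_0|v|\mathfrak e_0^2$. Thus

$$
\mathrm V_2\ge-(1-\sigma)\pi\int\mathfrak w_0|v|^2dt-\text{negligible}.\tag{6.8}
$$

*The term $\mathrm V_3$.* The region $|(t,x)|\ge T^2$ contributes $O(T^{-1})$, by the energy bound alone. For large $t_0$, Proposition 5.3 shows that $\ell=T^{-2\sigma}|t|$ when $T/2\le|t|\le T^2$. Also, $X$ does not depend on $\ell$ when $|x|\ge2\ell$. So in the remaining region $X\,\partial\chi_T$ is a fixed function, independent of the solution, that is smooth at scale $L=T^{1-2\sigma}$. Decompose it at that scale and apply Proposition 5.3:

$$
|\mathrm V_3|\lesssim T^{\sigma-1}(T/L)^3L^{1-1/30}+T^{-1}\lesssim T^{-\sigma}.
$$

Adding this to (6.7) and (6.8) shows that $c\,\mathcal S$ is negligible for some $c>0$. This proves Proposition 6.1. ∎

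## 7. The internal mode and the resonance: Fermi Golden Rule

**Proposition 7.1.** *For every $\kappa_0>0$, if $\varepsilon$ is small and $R$ is large, then $\mathcal Q\le\kappa_0\mathcal S+C_{\kappa_0}\mathcal E$.*

*Proof.* Put $\mathcal D=\mathcal S+\mathcal Q+\mathcal E$. By (3.4),

$$
\partial_tz(\mathbf u)=\big(z(p),-\lambda^2z(u)\big)+O(\mathfrak e_0^2),
$$

$$
\partial_t\mathfrak c(\mathbf u)=\big(\mathfrak c(p),\ -\mathfrak c(u)-\langle D_+(\mathcal Bu)_1,D_+g_0\rangle\big)+O(\mathfrak e_0^2).
$$

The inner product in the second equation is controlled by the kinetic energy of the core pieces. Its squared norm in $L^2(\mathfrak w_0dt)$ is therefore $O(\mathcal D)$.

The amplitude $z(u)$ is real, by the gauge condition. Let $z_+$ be the part of $z(u)^\flat$ with time frequency near $\lambda$. Let $\mathfrak c_\pm$ be the parts of $\mathfrak c(u)^\flat$ with frequency near $\pm1$. We let $(\mathfrak z,\nu)$ range over $(z_+,\lambda)$ and $(\mathfrak c_\pm,\pm1)$. The two equations above show that the functions

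$$
\dot{\mathfrak z}-i\nu\mathfrak z,\qquad z(\mathbf u)-2\operatorname{Re}(z_+,i\lambda z_+),\qquad\mathfrak c(\mathbf u)-(\mathfrak c_++\mathfrak c_-,\ i\mathfrak c_+-i\mathfrak c_-)
$$

have squared norm $O(\mathcal D)$ in $L^2(\mathfrak w_0dt)$. They are also $O(\varepsilon)$ pointwise.

Apply Lemma 4.3(b),(c) to the $\mathbf u_j$, and set $\mathcal A=\sum_{\mathfrak z}\int\mathfrak w_0|\mathfrak z|^4dt$. We obtain

$$
\mathcal Q\lesssim\mathcal A+\varepsilon^2\mathcal D+\mathcal E,\qquad\int\mathfrak w_0\|u-u_m\|^4_{H^1(B_{2K})}dt\le\kappa^4\mathcal Q+C_{\kappa,K}(\varepsilon^2\mathcal D+\mathcal E),\tag{7.1}
$$

where $u_m=2(\operatorname{Re}z_+)\mathcal Y+(\mathfrak c_++\mathfrak c_-)\mathcal R$ and $R\gg K$.

Let $\chi_K$ be a radial cut-off equal to $1$ on $B_K$ and supported in $B_{2K}$. With $\mathcal G$ from Proposition 4.1 and $G$ from Lemma 4.6, we use the test functions

$$
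\Gamma=\operatorname{Re}(z_+^2)\,\mathcal B^*(\chi_K\mathcal B\mathcal G)\qquad\text{and}\qquad\Gamma=\mathfrak c_\pm^2\,\mathcal B^*(\chi_KG,0).
$$

They are orthogonal to $\mathcal T$. They are also orthogonal to $\mathcal B^*(0,i\mathfrak a)$ for the real inner product, because $(\mathcal B\mathcal G)_2$ is real. Replace $\mathfrak w_0$ by its mollification at unit scale, which is comparable to it and has derivatives $O(\mathfrak w_0/\ell)$. Then (3.3) gives

$$
\int\operatorname{Re}\langle u,(\partial_t^2+\mathcal L)(\mathfrak w_0\Gamma)\rangle\,dt=\int\mathfrak w_0\operatorname{Re}\langle N(u),\Gamma\rangle\,dt+O(C_K\varepsilon\mathcal D).\tag{7.2}
$$

*The left side of (7.2).* The terms with derivatives of $\mathfrak w_0$ are bounded by $\kappa\mathcal Q+C_{\kappa,K}\mathcal E$. The function $(\partial_t^2+\mathcal L)\Gamma$ has time frequency near $\pm2\nu$. Up to errors of the same size, it therefore pairs only with $u^\sharp$. It consists of two parts:

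- the commutator with $\chi_K$, whose norm is $O(K^{-1/2}|\mathfrak z|^2)$;
- a term with coefficient $(\partial_t^2+4\nu^2)\mathfrak z^2$, whose norm in $L^2(\mathfrak w_0dt)$ is $O(\varepsilon\mathcal D^{1/2})$.

By (6.3), the left side is bounded by

$$
CK^{-1/2}\mathcal A^{1/2}\mathcal D^{1/2}+C_K\varepsilon\mathcal D+\kappa\mathcal Q+C_{\kappa,K}\mathcal E .
$$

*The right side of (7.2).* By (7.1), we may replace $N(u)$ by $N(u_m)$ at the cost of $C_K\kappa\mathcal Q+C_{\kappa,K}(\varepsilon^2\mathcal D+\mathcal E)$. The products that oscillate in time contribute $O(C_K\mathcal Q/R)$, after an integration by parts.

The frequencies $2\lambda$, $1+\lambda$ and $2$ are separated. So for the first test function only the source $z_+^2N(\mathcal Y)$ and its conjugate survive. For the second, the equivariant term in (4.2) drops out by angular orthogonality, and only $\mathfrak c_\pm^2\mathcal B^*(S,0)$ survives. What remains is $I_K\int\mathfrak w_0|\mathfrak z|^4dt$. As $K\to\infty$,

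$$
I_K\to4\lambda^2\langle N(\mathcal Y),\mathcal G\rangle\qquad\text{or}\qquad I_K\to4\langle S,G\rangle .
$$

Both limits are nonzero, by Proposition 4.1(ii) and Lemma 4.6.

Combining these estimates, for large $K$ we find

$$
\mathcal A\le\big(CK^{-1}+C_K(\kappa+R^{-1})+C_{\kappa,K}\,\varepsilon\big)\,\mathcal D+C_{\kappa,K}\,\mathcal E .
$$

Choose $K$, then $\kappa$, then $R$ and $\varepsilon$. The proposition follows from (7.1). ∎

## 8. Conclusion of the proof of Theorem 1.1

Fix $\varepsilon_0$ so that Propositions 6.1 and 7.1 together give $\mathcal S+\mathcal Q\lesssim\mathcal E$. For each large $R$, fix $T=T(R)$ with $T^{-\sigma}\le R^{\sigma-2}$. Then, for all sufficiently large $t_0$,

$$
\int\mathfrak s\,dt\lesssim\int\ell^{(\sigma-3)/2}\,\mathfrak s^{1/2}dt+R^{\sigma-2},\qquad\int\ell^{\sigma-3}dt\lesssim R^{\sigma-1}.\tag{8.1}
$$

Let $t_n\to\infty$. After passing to a subsequence, the measures

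$$
\mathfrak e(t_n+t,x')^4\,dt\,dx'+|v(t_n+t)|^2\,dt\otimes\delta_0
$$

converge vaguely to a Radon measure $\mathfrak m$. Put $\Omega_K=\{|t|<K,\ |x'|<K\}$. We have $\mathfrak w\lesssim R^{\sigma-1}$ everywhere, and $\mathfrak w\simeq R^{\sigma-1}$ on $\Omega_K$ when $R\gg K$.

By the Cauchy–Schwarz inequality, (8.1) gives $\int\mathfrak s\,dt\lesssim R^{\sigma-1}$. Hence $\mathfrak m(\Omega_K)\lesssim1$ for every $K$. So $\mathfrak m$ is a finite measure.

Now return to (8.1) and split $\mathfrak s=\mathfrak s_{\rm in}+\mathfrak s_{\rm out}$ into the contributions of $\Omega_K$ and of its complement. The first part contributes $O(C_KR^{\sigma-2})$ to the right side. For the second, the decay of $\chi_T$ makes the far tails uniformly small in $n$, so

$$
\limsup_{n\to\infty}\int\mathfrak s_{\rm out}\,dt\lesssim R^{\sigma-1}\,\mathfrak m(\Omega_K^c).
$$

Applying the Cauchy–Schwarz inequality again and dividing by $R^{\sigma-1}$, we obtain

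$$
\mathfrak m(\Omega_K)\lesssim\mathfrak m(\Omega_K^c)^{1/2}+C_KR^{-1}.
$$

Let $R\to\infty$ and then $K\to\infty$. Since $\mathfrak m$ is finite, we conclude that $\mathfrak m=0$.

The sequence $t_n$ was arbitrary. Hence, for every $K$,

$$
\int_{t-1}^t\int_{|x'|<K}\big(|\Pi|^2+|W|^2\big)\,dx'\,dt'\to0\qquad(t\to\infty).
$$

The local conservation law from Section 3.1 upgrades this to convergence at fixed times. Thus $\mathfrak e(t,\cdot)\to0$ locally uniformly. Since $|u|_{H^1}\lesssim\mathfrak e$ and $|\dot y|\lesssim\mathfrak e_0$, Theorem 1.1 follows. ∎

## References

[AGM] A. Alonso-Izquierdo, W. García Fuertes, J. Mateos Guilarte, *A note on BPS vortex bound states*, arXiv:1509.06632.

[Bo] E. B. Bogomolny, *The stability of classical solutions*, Sov. J. Nucl. Phys. 24 (1976).

[BM] J. Burzlaff, V. Moncrief, *The global existence of time-dependent vortex solutions*, J. Math. Phys. 26 (1985).

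[BP] V. Buslaev, G. Perelman, *On the stability of solitary waves for nonlinear Schrödinger equations*, Amer. Math. Soc. Transl. Ser. 2, 164 (1995).

[CLY] G. Chen, Y. Li, Z. Yang, *Asymptotic stability of moving kinks with an internal mode*, arXiv:2611.13279.

[De] J. Dereziński, *Asymptotic completeness of long-range N-body quantum systems*, Ann. of Math. 138 (1993).

[Gr] G. M. Graf, *Asymptotic completeness for N-body short-range quantum systems: a new proof*, Comm. Math. Phys. 132 (1990).

[Gu] S. Gustafson, *Dynamic stability of magnetic vortices*, Nonlinearity 15 (2002).

[GS] S. Gustafson, I. M. Sigal, *The stability of magnetic vortices*, Comm. Math. Phys. 212 (2000).

[Ha] A. Halavati, *Quantitative stability of Yang–Mills–Higgs instantons in two dimensions*, arXiv:2310.04866.

[JT] A. Jaffe, C. Taubes, *Vortices and Monopoles*, Birkhäuser, 1980.

[Ka] T. Kato, *Growth properties of solutions of the reduced wave equation with a variable coefficient*, Comm. Pure Appl. Math. 12 (1959).

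[KM] M. Kowalczyk, Y. Martel, *Kink dynamics under odd perturbations for (1+1)-scalar field models with one internal mode*, preprint, 2022.

[KMM] M. Kowalczyk, Y. Martel, C. Muñoz, *Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space*, J. Amer. Math. Soc. 30 (2017).

[KMMV] M. Kowalczyk, Y. Martel, C. Muñoz, H. Van Den Bosch, *A sufficient condition for asymptotic stability of kinks in general (1+1)-scalar field models*, Ann. PDE 7 (2021).

[LL] J.-M. Lasry, P.-L. Lions, *A remark on regularization in Hilbert spaces*, Israel J. Math. 55 (1986).

[L1] J. Lührmann, J. M. Palacios, F. Pusateri, W. Schlag, S. Shahshahani, *Asymptotic stability of the degree-one vortex in the abelian Yang–Mills–Higgs model: Spectral theory and numerics*, arXiv:2608.10608.

[L3] J. Lührmann, J. M. Palacios, F. Pusateri, W. Schlag, S. Shahshahani, *Asymptotic stability of the degree-one vortex in the abelian Yang–Mills–Higgs model*, arXiv:2608.10610.

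[MM] Y. Martel, F. Merle, *Asymptotic stability of solitons for subcritical generalized KdV equations*, Arch. Ration. Mech. Anal. 157 (2001).

[Si] I. M. Sigal, *Non-linear wave and Schrödinger equations I. Instability of periodic and quasiperiodic solutions*, Comm. Math. Phys. 153 (1993).

[SW] A. Soffer, M. I. Weinstein, *Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations*, Invent. Math. 136 (1999).

[St] D. Stuart, *Dynamics of abelian Higgs vortices in the near Bogomolny regime*, Comm. Math. Phys. 159 (1994).

[We] E. J. Weinberg, *Multivortex solutions of the Ginzburg–Landau equations*, Phys. Rev. D 19 (1979).

[Zh] J. Zhao, *Convergence of the self-dual abelian Higgs gradient flow*, arXiv:2603.24900.
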